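\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb{R}}\newcommand{\Z}{\mathbb{Z}}\newcommand{\T}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}\newcommand{\cI}{\mathcal{I}}\newcommand{\cL}{\mathcal{L}}
\newcommand{\w}{\omega}\newcommand{\al}{\alpha}\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}\newcommand{\vp}{\varphi}\newcommand{\si}{\sigma}
\newcommand{\ka}{\kappa}\newcommand{\we}{\wedge}\newcommand{\les}{\lesssim}
\newcommand{\av}{\operatorname{av}}
\newcounter{st}[section]\renewcommand{\thest}{\thesection.\arabic{st}}
\newcommand{\nbf}[1]{\refstepcounter{st}\bigbreak\noindent\textbf{\thest\ #1}\ }
\newcommand{\nit}[1]{\smallbreak\noindent\textit{#1.}\ }
\newcommand{\qed}{\hfill$\square$\medbreak}

\title{\bf Nearly parallel $G_2$ structures of arbitrarily small diameter}
\author{Claude}
\date{Autonomous unpublished manuscript}
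\begin{document}\maketitle

\begin{abstract}
We construct closed simply connected 7-manifolds with nearly parallel $G_2$-structures whose Einstein metrics satisfy $\mathrm{Ric}=6g$ and have arbitrarily small diameter. Thus, in dimension 7, positive Einstein metrics admit neither a universal lower bound for the diameter nor a universal upper bound for the first eigenvalue. The examples are obtained by attaching Atiyah--Hitchin spaces to a quotient of a circle bundle over an open half-flat 6-manifold.
\end{abstract}

\section*{Introduction}

A $G_2$-structure with 3-form $\vp$ is \textit{nearly parallel} if $d\vp=\la*\!\vp$ for a constant $\la\ne0$, so that its intrinsic torsion lies in the 1-dimensional class $\mathcal X_1$. After scaling to $\la=4$, its metric satisfies $\mathrm{Ric}=6g$ and the metric cone has holonomy in $Spin(7)$ \cite{FKMS}. By Myers' theorem the diameter is at most $\pi$.

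It is natural to ask whether the diameter is also bounded below. Collins, Jafferis, Vafa, Xu and Yau \cite{CJVXY} studied Sasaki--Einstein manifolds and quotients of spheres. They conjectured that, in each dimension, Einstein manifolds with a fixed positive constant have diameter bounded below and first eigenvalue bounded above. In dimension 7 this would rule out what physicists call scale separation for Freund--Rubin compactifications. We show in Theorem~\ref{main} and its corollary that both bounds fail:
\begin{quote}\it
There is a sequence of closed simply connected 7-manifolds with $G_2$-structures satisfying $d\vp=4*\!\vp$ whose diameters tend to zero.
\end{quote}
The construction produces metrics with no Killing fields. In this respect it differs from the homogeneous, Sasaki--Einstein and squashed 3-Sasakian examples \cite{FKMS}, and from the recent example of cohomogeneity one \cite{SS}.

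The starting point is the description by Chiossi and Salamon \cite{CS} of a $G_2$-structure on a circle bundle in terms of an $SU(3)$-structure $(\w,\psi_\pm)$ on the base and a multiple $\al$ of a connection form:
\begin{equation}\label{phi0}
\vp_0=\w\we\al+\psi_+,\qquad *\vp_0=\psi_-\we\al+\tfrac12\w^2.
\end{equation}
This structure is nearly parallel when
\begin{equation}\label{np}
d\w=\la\psi_-,\qquad d\psi_++\w\we d\al=\tfrac12\la\w^2.
\end{equation}
On a suitable torus bundle over a K3 surface these equations can be solved with $\la$ small, except that the 2-form required of $d\al$ is not closed. We concentrate its derivative on the fixed set of an involution, divide by the involution, and replace the fixed set by a family of Atiyah--Hitchin spaces.

This mechanism comes from physics. Non-closed, or `smeared', solutions on the Iwasawa manifold were studied by Caviezel et al.\ \cite{Cav}, and are related by T-duality to those of \cite{DGKT}. Cribiori, Junghans, Van Hemelryck, Van Riet and Wrase \cite{Crib} found scalings in which they should lift to Einstein 7-manifolds of small diameter; see also \cite{VH}. Their arguments are formal, and concern an orbifold on which the fixed sets intersect. Here the Iwasawa manifold is replaced by a torus bundle over K3, in the manner of \cite{GP}. We then divide by an Enriques involution, as was done for $\mathrm{K3}\times T^2$ in \cite{FHSV}, so that the base is smooth and the fixed sets are disjoint. The role of the Atiyah--Hitchin space is explained in \cite{Sen}, and Foscolo \cite{Fos} carried out the corresponding gluing for hyperk\"ahler 4-manifolds. Non-compact metrics with holonomy $G_2$ built from collapsed circle bundles, or with ends of dihedral type, are due to Foscolo, Haskins and Nordstr\"om \cite{FHN,FHN2}.

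Sections 1 and 2 describe the 6-manifold and the smeared solution, and compute the finitely many eigenvalues on which the construction depends. Sections 3 and 4 produce a closed 7-manifold with an approximate solution. Section 5 inverts the linearized operator with an arbitrarily small loss. The last section finds a nearby structure with no torsion in the 27-dimensional class $\mathcal X_3$, and shows that it is conformal to a nearly parallel one.

Throughout, $\la>0$ tends to zero. Constants implicit in $O(\cdot)$ and $\les$ do not depend on $\la$. We write $\Theta(\vp)=*_\vp\vp$, and $(i,j,k)$ denotes a cyclic permutation of $(1,2,3)$.

\section{A half-flat torus bundle}

We need a K3 surface whose periods are tied to the fixed sets of two involutions. Homology and cohomology classes are identified by Poincar\'e duality.

\nbf{Lemma}\label{K3} There is a hyperk\"ahler K3 surface $(S,\w_1,\w_2,\w_3)$ with commuting isometric involutions $\si_1,\si_2$ such that, for $i=1,2$:

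(i) $\si_i$ preserves $\w_i$ and changes the sign of the other two forms;

(ii) the fixed set $C_i$ of $\si_i$ is a connected surface, and $\iota=\si_1\si_2$ has no fixed points;

(iii) $[\w_i]=[C_i]$, these two classes are primitive and congruent modulo 2, and $[\w_3]$ is a real multiple of an integral class.

\nit{Proof} Let $P\subset\mathbb{CP}^4$ be the anticanonical image of the plane blown up at five general real points. Let $q$ be a positive definite real quadratic form cutting out a smooth curve on $P$, and let $S$ be the double cover $w^2=q$. Take $\si_1$ to be $w\mapsto-w$ and $\si_2$ to be complex conjugation. Then $C_1=\{w=0\}$ has genus 5. So does $C_2$, which is the orientation cover of $P(\R)=\#6\,\mathbb{RP}^2$. Positivity of $q$ makes $\iota$ free.

Let $\w_1$ be the Ricci-flat K\"ahler form in the hyperplane class $[C_1]$. A suitably normalized holomorphic form $\w_2+i\w_3$ gives (i). Each $\si_i$ is holomorphic for the $i$th complex structure, which orients $C_i$, and $\iota$ is an Enriques involution for the third.

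We use standard facts about such involutions \cite{DIK,Nik}. Since $C_i$ is connected of genus 5, the $\si_i$-invariant lattice $H_i$ has rank 6 and discriminant $2^6$. It is therefore the pullback of $H^2(S/\si_i,\Z)$, an odd unimodular lattice of signature $(1,5)$. The class $[C_i]$ is the pullback of the anticanonical class, which is characteristic of square 4 and hence primitive.

Conjugation acts as $-1$ on $H^2(P)$. Thus $H_1$ and $H_2$ are orthogonal and lie in the anti-invariant lattice $H$ of $\iota$. As $H$ has rank 12 and discriminant $2^{10}$, their sum has index 2. By Arnold's lemma $P(\R)$ is characteristic in $P$, and pulling back gives $[C_2]\equiv[C_1]$ modulo 2. So $H$ is generated by $H_1$, $H_2$ and $\frac12[C_1+C_2]$.

No $x\in H$ orthogonal to $C_1,C_2$ has square $-2$. To see this, write $2x$ as the sum of the pullbacks of classes $x_i\in H^2(S/\si_i,\Z)$, so that $x^2=\frac12(x_1^2+x_2^2)$. Each $x_i$ lies in the orthogonal complement of the canonical class, which is even and negative definite. If both $x_i$ are divisible by 2, then 4 divides $x^2$. Otherwise both are characteristic, so $x_i^2\equiv4$ modulo 8 and $x^2\le-4$.

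Both $\si_i$ act as $-1$ on $H^\perp$. By the last paragraph, a positive class in $H^\perp\otimes\R$ is orthogonal to a $(-2)$-class in $\langle C_1,C_2\rangle^\perp$ only if it lies on a locally finite union of hyperplanes. Choose a multiple of a rational class off these hyperplanes, close to $[\w_3]$ and with the same square. By Yau's theorem we may replace $\w_3$ by the Ricci-flat form in this class, keeping $\w_1,\w_2$.

In the new second complex structure, $C_2$ is an irreducible curve of square 8 that is orthogonal to no $(-2)$-curve. It is therefore ample, and we may replace $\w_2$ by the Ricci-flat form in $[C_2]$, keeping $\w_1,\w_3$. Uniqueness in Yau's theorem preserves (i) at both steps.\qed

The periods of $(\w_1,-\w_2)$ form a lattice $\Gamma\subset\Z^2$. It projects onto each factor and is invariant under both coordinate reflections, so (iii) gives $\Gamma=\{(p,q):p\equiv q \bmod 2\}$. Put $\T=\R^2/\Gamma$, and let $X\to S$ be the principal $\T$-bundle with a connection satisfying
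\[d\theta_1=\w_1,\qquad d\theta_2=-\w_2.\]
The homotopy sequence shows that $X$ is simply connected and that $H_2(X,\Z)$ is free. Hence $H_3(X,\Z)$ is free. Moreover $H^2(X,\R)$ is pulled back from $S$.

Set $\al_i=\la\theta_i$ and $\al_{12}=\al_1\we\al_2$. The forms
\[\w=\w_3+\al_{12},\qquad \psi_++i\psi_-=(\w_1+i\w_2)\we(\al_1+i\al_2)\]
define an $SU(3)$-structure. Its metric $g_\la$ has bounded curvature and collapses to $S$. We have
\begin{equation}\label{half}
d\w=\la\psi_-,\qquad d\psi_+=2\la\,\w_3^2,
\end{equation}
so the structure is half-flat in the sense of \cite{CS} after a change of phase by $\pi/2$.

Since $S$ is simply connected, $\si_i$ lifts to a map $\tilde\si_i$ of $X$ that preserves $\theta_i$ and changes the sign of the other connection form. Choose the lift to fix a point over $C_i$. It is then an involution, and its fixed set $L_i$ is a bundle over $C_i$ whose fibre is one circle of $\theta_i$-length 2.

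The product $\tilde\iota=\tilde\si_1\tilde\si_2$ acts as $-1$ on $\T$, so its square is a translation of order $n=1$ or $2$. The value of $n$ will not matter. The cyclic group $\langle\tilde\iota\rangle$ acts freely and preserves the $SU(3)$-structure. On
\[Z=X/\langle\tilde\iota\rangle\]
both $\tilde\si_i$ induce the same involution $\si$. The form $\psi_+$ is even under $\si$, while $\w$ and $\psi_-$ are odd. The fixed set $L$ of $\si$ is doubly covered by $L_1\sqcup L_2$, and we orient it by $\psi_+$.

At a point of $L$, choose linear coordinates $x_i+iy_i$ in which $TL=\{y=0\}$ and
\begin{equation}\label{flat}
\w=\sum dx_i\we dy_i,\quad \psi_+=dx_{123}-\sum dx_i\we dy_{jk},\quad \psi_-=\sum dy_i\we dx_{jk}-dy_{123}.
\end{equation}
We orient the normal space by $dy_{123}$. Then $\w^3$ is a positive multiple of $dy_{123}\we dx_{123}$. Because $\T$ has area 2, Lemma~\ref{K3}(iii) yields
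\begin{equation}\label{tad}
\int_{L_1+L_2}\theta_i\we\ka=-\int_X d(\theta_1\we\theta_2)\we\theta_i\we\ka\qquad(i=1,2)
\end{equation}
for every closed 2-form $\ka$ on $S$. Both sides equal $2\int_S\w_1\we\ka$ when $i=1$, and $-2\int_S\w_2\we\ka$ when $i=2$.

\section{Smeared $G_2$ structures}

Given \eqref{half}, the equations \eqref{np} would hold if $d\al$ were equal to
\[F_*=\tfrac12\la\,(5\al_{12}-3\w_3).\]
This is impossible, since $dF_*=\frac52\la^2\psi_-$. We nevertheless define an operator $d_*$ by the Leibniz rule, with $d_*\al=F_*$ and $d_*=d$ on forms on $X$. Let $\cH$ be the finite-dimensional space of 3-forms
\begin{equation}\label{H}
u=\ka\we\al+b,\qquad \ka=\ka_3+c\,\al_{12},\qquad b=\ka_1\we\al_1+\ka_2\we\al_2,
\end{equation}
where $c\in\R$ and $\ka_i$ is a harmonic 2-form on $S$ that transforms like $\w_i$ under $\si_1,\si_2$. If $\al$ is declared odd under both involutions, $\cH$ is the space of invariant harmonic 3-forms on $S\times T^3$. There are no invariant harmonic 1-forms.

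\nbf{Lemma}\label{spec} On $\cH$ we have $*d_*=\la T$, where $T$ is an endomorphism independent of $\la$. It fixes $\vp_0$, and its eigenvalues are $1,\ 4,\ 0,\ -\frac52$.

\nit{Proof} Put $u_0=\al_{12}\we\al$, $u_1=\w_1\we\al_1$, $u_2=-\w_2\we\al_2$ and $u_3=\w_3\we\al$. Their sum is $\vp_0$, and their Hodge duals are
\[\tfrac12\w_3^2,\qquad \w_1\we\al_2\we\al,\qquad \w_2\we\al_1\we\al,\qquad \w_3\we\al_{12}.\]
It follows that
\[Tu_0=u_1+u_2-\tfrac32u_3,\qquad Tu_1=Tu_2=2u_0,\qquad Tu_3=-3u_0+\tfrac52u_3.\]
The rest of $\cH$ is spanned by terms in which $\ka_i=\ka_i^-$ is anti-self-dual. Then $\ka_i^-\we\w_j=0$ for all $j$, and $*(\ka_3^-\we\al)=-\ka_3^-\we\al_{12}$. Table~1 lists the eigenvectors.\qed

\begin{table}[ht]\centering\caption{The spectrum of $T$}\smallskip
$\begin{array}{|c|l|}\hline
1 & u_0+u_1+u_2+u_3\\\hline
4 & 4u_0+u_1+u_2-4u_3\\\hline
0 & u_1-u_2,\quad \ka_1^-\we\al_1,\quad \ka_2^-\we\al_2\\\hline
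-5/2 & 10u_0-4u_1-4u_2+3u_3,\quad \ka_3^-\we\al\\\hline
\end{array}$
\end{table}

Infinitesimal nearly parallel deformations correspond to the eigenvalue $-1$. Its absence is what will make the gluing unobstructed.

\section{Fibred $G_2$ structures}

We now construct a circle bundle over $Z^\circ=Z\setminus L$ whose curvature is close to $F_*$ away from $L$. Call a form on $X$ or $Z$ \textit{admissible} if it vanishes whenever two of its arguments are tangent to the torus fibre. A fixed smooth admissible form is $O(\la^{-1})$ for $g_\la$.

Parametrize a neighbourhood of $L_i$ by pairs $(v,t)$, with $v$ normal to $C_i$ and $t\in\R$. To do so, lift the geodesic $\exp(sv)$ horizontally and then translate by $t$ in the direction of $\T$ normal to $L_i$. This descends to a tubular neighbourhood $U=\{r<4r_0\}$ of $L$ on which $\si(v,t)=(-v,-t)$. Here $r_0$ is small and fixed, and
\[r^2=|v|^2+t^2,\qquad \rho^2=|v|^2+\la^2t^2.\]
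Outside $U$, let $\rho$ be $\la$ plus the distance in $S$ to $C_1\cup C_2$. The two definitions are comparable on $\partial U$.

Let $\vartheta$ be the connection form on the unit normal bundle of $C_i$, and put $h=t/r$. The 2-form $2\,d(h\vartheta)$ is smooth on $U\setminus L$, closed, odd and admissible. Choose the sign of $\vartheta$ so that its integral over a normal sphere is $-8\pi$. Let $K$ be its product with a cutoff function of $r$ that equals 1 for $r\le3r_0$ and is supported in $U$. As currents,
\[dK=-8\pi\delta_L+\Omega,\]
where $\Omega$ is smooth and admissible.

\nbf{Lemma}\label{bundle} There is a line bundle $\cL$ on $Z^\circ$ of degree $-2$ on the normal spheres of $L$. The circle bundle of $\cL\otimes\si^*\cL^{-1}$ has a connection, odd under the natural lift of $\si$, with curvature
\[8\pi n\,\theta_1\we\theta_2+K+K',\]
where $K'$ is smooth on $Z$ and admissible.

\nit{Proof} Suppose first that $\Phi$ is a closed admissible 3-form on $X$ with $\int\Phi\we\theta_i\we\ka=0$ for $i=1,2$ and all closed $\ka$ on $S$. We claim that it has an admissible primitive. By the homotopy formula for translations, $\Phi$ differs from its $\T$-average by the derivative of a horizontal form. The average is $\theta_1\we\Phi_1+\theta_2\we\Phi_2+\Phi_0$, with coefficients on $S$. The forms $\Phi_1,\Phi_2$ are closed, and exact by hypothesis. Subtracting the derivative of an admissible form leaves a closed 3-form on $S$, which is exact. This proves the claim.

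Lift $K$ and $\Omega$ to $X$, and let $K_0,\Omega_0$ be their parts near $L_1\cup L_2$. Admissibility gives $K_0\we d(\theta_i\we\ka)=0$, so
\[\int_X\Omega_0\we\theta_i\we\ka=8\pi\int_{L_1+L_2}\theta_i\we\ka.\]
By \eqref{tad}, the claim applies to $\Omega_0+8\pi\,d(\theta_1\we\theta_2)$.

There are two consequences. First, $[L_1+L_2]$ vanishes over $\R$, and hence over $\Z$. Pushing forward gives $2[L]=0$ in $H_3(Z,\Z)$, and the Gysin sequence provides $\cL$. Second, after adding the image under $\tilde\iota$ if $n=2$ and averaging, we find an odd admissible $K'$ on $Z$ for which the form in the statement is closed on $Z^\circ$.

That form has the correct periods on normal spheres. Its class therefore differs from the required curvature class by one pulled back from $S$, which we absorb into $K'$. Finally, average a connection with this curvature under the lift of $\si$.\qed

By Lemma~\ref{K3}(iii), there is a line bundle $\cL'$ on $S/\iota$ with curvature $-\frac12k\w_3$ for some $k>0$. For a large integer $N$, put $\cL_N=\cL\otimes(\cL')^N$ and let $Y\to Z^\circ$ be the circle bundle of $\cL_N\otimes\si^*\cL_N^{-1}$. It carries a free involution, again denoted by $\si$, that reverses the fibres. From now on we take
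\begin{equation}\label{scale}
\la^2=\frac{24\pi n}{5kN},\qquad \ep=\frac{5\la^3}{16\pi n}.
\end{equation}
These values are chosen so that $\ep(8\pi n\,\theta_1\we\theta_2-Nk\w_3)=F_*$.

Close to $L$ we want $K$ to be round for $g_\la$. Use a cutoff function of $\rho/\la$ to interpolate between $\la t/\rho$ for $\rho\le r_0\la$ and $h$ for $\rho\ge2r_0\la$. Call the result $h_\la$, and add $2(h_\la-h)\vartheta$ to the connection. This 1-form is smooth on $Z^\circ$, because $h_\la-h$ vanishes to second order along $v=0$. Let $\al$ be $\ep$ times the resulting connection form. Then
\begin{equation}\label{da}
d\al=F_*+\ep K_\la+\ep K',\qquad
|K_\la|\les\begin{cases}\rho^{-2},&\rho\le r_0\la,\\ \la^{-1}\rho^{-2},&\rho\ge r_0\la,\end{cases}
\end{equation}
where $K_\la$ is defined like $K$ with $h_\la$ in place of $h$. We still have $dK_\la=\Omega$ on $Z^\circ$. The bounds follow by differentiating $h_\la$, using $|dt|\les\la^{-1}$ and $r\ge\rho$.

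In this section and the next, pointwise estimates persist under differentiation. Each derivative costs a factor $O(\rho^{-1})$ where $\rho\le r_0\la$, and $O(\la^{-2})$ elsewhere.

Let $\cI$ be the homotopy operator of the contraction $(v,t)\mapsto(sv,st)$ of $U$. Thus $\gamma=\gamma|_L+d\cI\gamma+\cI d\gamma$, where forms on $L$ are pulled back by the projection. The contractions are uniformly Lipschitz for $g_\la$, so $|\cI\gamma|\les\rho\sup|\gamma|$. For $u\in\cH$ as in \eqref{H}, define a $\si$-invariant form on $Y$ by
\[\hat u=u-\ep K_\la\we\cI\ka.\]

\nbf{Lemma}\label{lift} Where $\rho\ge\la^2$, and relative to $g_\la+\al^2$,
\[\hat u=u+O(\la),\qquad d\hat u=\la*Tu+O(\la^2).\]
Where $\rho\le r_0\la$, we have $\hat u=b|_L+d\Xi+\la\Pi$, with
\begin{equation}\label{XiPi}
\Xi=\cI\ka\we\al+\cI\hat b,\qquad \la\Pi=\cI d\ka\we\al+\cI d\hat b,\qquad \hat b=b+\cI\ka\we(F_*+\ep K').
\end{equation}

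\nit{Proof} Since $\ka$ is odd, $\ka|_L=0$ and $\ka=d\cI\ka+\cI d\ka$. Hence
\[d\hat u=d_*u+\ep K'\we\ka+\ep K_\la\we\cI d\ka-\ep\,\Omega\we\cI\ka.\]
Now $\ep K'$ and $\ep\Omega$ are $O(\la^2)$, and $d\ka=O(\la)$. By \eqref{da}, $\ep\rho|K_\la|\les\la$ for $\rho\ge\la^2$. This gives the first assertion. Expanding $d(\cI\ka\we\al)$ shows that
\[\hat u=d(\cI\ka\we\al)+\cI d\ka\we\al+\hat b.\]
The second assertion follows from the homotopy formula for $\hat b$, which is smooth across $L$.\qed

\section{Atiyah--Hitchin cores}

We recall the properties of the Atiyah--Hitchin manifold $A$ that will be used \cite{AH,Fos}. It is a complete hyperk\"ahler 4-manifold that retracts onto $\mathbb{RP}^2$ and has cubic curvature decay. Its end is the quotient of the circle bundle of degree $-4$ over the exterior of a ball in $\R^3$ by an involution that covers $y\mapsto-y$ and reverses the fibres. The fibre generates $\pi_1(A)=\Z_2$. Scale $A$ so that the fibres have asymptotic length $2\pi\ep$. Up to terms exponentially small in $|y|/\ep$, its K\"ahler forms are then
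\[\gamma_i=\al_0\we dy_i+V\,dy_{jk},\qquad V=1-\frac{2\ep}{|y|},\qquad d\al_0=-*dV.\]
Extend $|y|$ to a smooth function $\rho\ge\ep$ on $A$.

We have $H^2(A,\R)=0$, and the end has no first real cohomology. So there are primitives $\beta_i$ of $\gamma_i$ and $\upsilon$ of $\frac12\gamma_1^2$, all of size $O(\rho)$, such that on the end
\begin{equation}\label{prim}
\beta_i=-y_i\al_0+\cI dy_{jk}+O(\ep),\qquad \upsilon=-\cI dy_{123}\we\al_0+O(\ep).
\end{equation}
Indeed, the derivatives of the leading terms differ from the desired forms by $O(\ep/\rho)$. These differences are homogeneous up to exponentially small terms, and can be integrated radially. To extend $\upsilon$ over $A$, one first adds a suitable multiple of the closed form $\ep\,\al_0\we d\al_0$.

Fix an oriented $g_1$-orthonormal frame of the 3-manifold $L$. Rescaling the circle direction turns it into a $g_\la$-orthonormal frame $e_i$, whose dual coframe satisfies $|de^i|\les\la^{-1}$. Writing normal vectors as $\sum y_iJe_i$ identifies $\{\rho\le r_0\la\}$ with the product of $L$ and a ball. Here $|y|=\rho$, and $y$ is the image of $(v,\la t)$ under a bundle isometry independent of $\la$. In this chart \eqref{flat} holds, with $e^i$ for $dx_i$, up to $O(\rho/\la)$.

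\nbf{Lemma}\label{ident} Over $\{0<\rho\le r_0\la\}$, the bundle $Y$ with its involution is isomorphic to the pullback of the model bundle over $\R^3\setminus0$, in such a way that $\al=\al_0+O(\ep/\rho)$.

\nit{Proof} By the K\"unneth formula, $\cL_N=E\otimes E_0$ with $E$ pulled back from $L$ and $E_0$ from $S^2$. The bundle $E\otimes\si^*E^{-1}=E\otimes E^{-1}$ has a canonical invariant trivialization. So $Y$ is pulled back, with its involution, from $S^2$. There it is determined by its degree, which is $-4$.

The form $K_\la-\ep^{-1}d\al_0$ is pulled back from a fixed closed odd form on $L\times S^2$ with zero integral over $S^2$. It therefore has a fixed odd primitive, of size $O(1/\rho)$. The rest of the curvature, $\ep^{-1}F_*+K'$, is closed, odd and $O(\la^{-2})$. Its primitive under $\cI$ is also $O(1/\rho)$. After subtracting these two primitives, the connections differ by a closed odd 1-form. Since $\si$ acts trivially on $H^1(L\times S^2)$, this is the derivative of an odd function, and an equivariant gauge transformation removes it.\qed

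Using Lemma~\ref{ident}, we glue $\{\rho\ge\la^2\}\subset Y/\si$ to $\{\rho\le2\la^2\}\subset L\times A$. The result is a closed 7-manifold $M=M_N$.

\nbf{Proposition}\label{approx} There is a $G_2$-structure $\vp$ on $M$ for which
\[\chi_0=\Theta(\vp)-\la^{-1}d\vp\]
satisfies $\ep^j|\nabla^j\chi_0|\les\la$ for each $j$. In the same sense, its metric $g$ is within $O(\la)$ of $g_\la+\al^2$ for $\rho\ge\la^2$, and of the product metric on $L\times A$ for $\rho\le2\la^2$.

Moreover, for each $u\in\cH$ there is a form $\tilde u$ on $M$ that equals $\hat u$ for $\rho\ge2\la^2$ and satisfies $|\tilde u|\les1$ and $|d\tilde u|\les\la$ everywhere.

\nit{Proof} The product $G_2$-structure on $L\times A$ is given by
\[\vp_A=e^{123}-\sum e^i\we\gamma_i,\qquad \Theta(\vp_A)=\tfrac12\gamma_1^2-\sum e^{jk}\we\gamma_i.\]
Put $\Xi_A=\sum e^i\we\beta_i$ and $\Pi_A=\upsilon-\sum e^{jk}\we\beta_i$. For $\rho\le2\la^2$,
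\[e^{123}+d\Xi_A=\vp_A+O(\la),\qquad d\Pi_A=\Theta(\vp_A)+O(\la).\]

Now take $u=\vp_0$ in Lemma~\ref{lift}, so that $\ka=\w$, $b=\psi_+$ and $b|_L=e^{123}$. We have $d\ka=\la\psi_-$ and $\hat b=\psi_++O(\la)$. Since $F_*$ solves \eqref{np}, we also have $d\hat b=\frac12\la\w^2+O(\la^2)$ near $L$. Substitute \eqref{flat} into \eqref{XiPi}, and compare with \eqref{prim} by means of Lemma~\ref{ident}. On the region $\la^2\le\rho\le2\la^2$, where $\rho/\la$ and $\ep/\rho$ are both $O(\la)$, this gives
\[\Xi=\Xi_A+O(\la\rho),\qquad \Pi=\Pi_A+O(\la\rho).\]

Let $\zeta$ be a function of $\rho/\la^2$ that passes from 0 to 1 across this region. Set $\vp=\hat\vp_0$ for $\rho\ge2\la^2$, and elsewhere
\[\vp=e^{123}+d\big(\zeta\Xi+(1-\zeta)\Xi_A\big)+\la\big(\zeta\Pi+(1-\zeta)\Pi_A\big).\]
For $\rho\le2\la^2$ we obtain $\vp=\vp_A+O(\la)$ and $\la^{-1}d\vp=\Theta(\vp_A)+O(\la)$. For $\rho\ge2\la^2$ the estimate follows from Lemma~\ref{lift} and $T\vp_0=\vp_0$.

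For general $u$, the forms $\Xi,\Pi$ are $O(\rho)$ on the gluing region. We may therefore take $\tilde u=b|_L+d(\zeta\Xi)+\la\zeta\Pi$ for $\rho\le2\la^2$.\qed

\nit{Remark} The sign in \eqref{tad} matters. It forces the degree of $Y$ about $L$ to be negative once $\ep>0$. Taub--NUT spaces, which have degree $+1$, could not replace $A$.

\section{Linear estimates}

The aim of this section is to invert $*+\la^{-1}d$ on 3-forms. We write $D=d+d^*$, and $\|\cdot\|$ denotes an $L^2$ norm. The first step shows that forms cannot concentrate in the cores.

\nbf{Lemma}\label{hardy} Compactly supported forms on $A$ satisfy $\|a/\rho\|\les\|Da\|$.

\nit{Proof} By scaling, take $\ep=1$. The Hardy inequality of $\R^3$ on the end, with the Poincar\'e inequality on a compact set, gives $\|a/\rho\|\les\|\nabla a\|$. The curvature term of the Weitzenb\"ock formula vanishes except on anti-self-dual 2-forms, so only these need be considered. For them,
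\[\|\nabla a\|^2\le\|Da\|^2+C\int\rho^{-3}|a|^2.\]
Suppose that $\|a_m/\rho\|=1$ and $\|Da_m\|\to0$. The last integral is then bounded below, and it converges along a subsequence by Rellich's theorem. The weak limit is a non-zero closed anti-self-dual form $a$ with $a/\rho\in L^2$.

The mean value inequality gives $|a|=O(\rho^{-1/2})$. By the refined Kato inequality $|\nabla a|^2\ge\frac32|\nabla|a||^2$ of \cite{Sea}, the function $f=|a|^{1/2}$ satisfies $d^*df\le C\rho^{-3}f$. Compare it on the end with the supersolutions $C'\rho^{-9/10}+\delta\rho^{-1/10}$, and let $\delta\to0$. We find $|a|=O(\rho^{-9/5})$, so $a\in L^2$.

By Hitchin \cite{Hit}, the $L^2$ harmonic forms on the double cover of $A$ are the multiples of Sen's form. That form has non-zero integral over the sphere covering $\mathbb{RP}^2$, so it does not descend to $A$. This is a contradiction.\qed

It is convenient to use a second metric $g'$ on $M$. Put $\ell=|\log\la|$. Let $g'$ be the product metric for $\rho\le\frac12\ell\ep$ and $g_\la+\al^2$ for $\rho\ge\ell\ep$, with a cutoff in between. Then $g'=g+o(1)$ uniformly. For $\rho\le\ell^2\ep$, the difference between $g'$ and the product metric is $o(1)$ and its derivative is $o(1/\rho)$. Until further notice, $D$ and all norms refer to $g'$, and $\|a\|_1=\|Da\|+\|a\|$.

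Let $\zeta$ now be a logarithmic cutoff, equal to 0 for $\rho\le\ell\ep$ and to 1 for $\rho\ge\ell^2\ep$, so that $|d\zeta|=o(1/\rho)$. For a form $a$ on $M$, let $\bar a$ be the average of $\zeta a$ over the circles of $Y$. We can write $\bar a=a'\we\al+a''$ with $a',a''$ smooth on $Z$. Let $D_0$ denote the operator $d+d^*$ of $(Z,g_\la)$, applied to $a'$ and $a''$.

\nbf{Lemma}\label{reduce} Every form $a$ on $M$ satisfies
\[\|a-\bar a\|\les\ell^2\ep\,\|a\|_1,\qquad \|D_0\bar a\|\le\|Da\|+o(1)\|a\|_1.\]

\nit{Proof} For a function $f$ on $Z$ we have
\begin{equation}\label{scalar}
\int_{\rho\le s}f^2\les s\,\|f\|_{H^1}^2,\qquad
\int_{\rho\le s}\frac{f^2}{\rho^2}\les\Big(1+\frac s{\la^2}\Big)\|f\|^2_{H^1},
\end{equation}
the second for $s\le r_0\la$. The first is the trace inequality on $S$, applied to the fibrewise $L^2$ norm of $f$. For the second, subtract from $f$ its mean on each normal ball $\{\rho\le r_0\la\}$, and use the Hardy--Poincar\'e inequality on a 3-ball. The mean contributes at most $Cs\la^{-3}\int_{\rho\le r_0\la}f^2$, to which the first inequality applies.

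By \eqref{da}, $|d\al|$ is bounded by a constant times
\[\frac1{\ell\rho},\qquad\frac\la\rho,\qquad 1,\qquad\la\]
on the four ranges of $\rho$ that begin at $\ell\ep,\ \la^2,\ r_0\la,\ \la^{1/2}$ respectively. So \eqref{scalar} shows that any form $c$ supported in $\{\rho\ge\ell\ep\}$ satisfies
\begin{equation}\label{small}
\big\||d\al|\,c\big\|=o(1)\big(\|\tilde\nabla c\|+\|c\|\big).
\end{equation}
Here $\tilde\nabla$ is the pullback of the Levi-Civita connection of $g_\la$, extended by making $\al$ parallel. It has bounded curvature and torsion $O(|d\al|)$, and its Dirac operator differs from $D$ by a term of order zero and size $O(|d\al|)$. Its Weitzenb\"ock formula and \eqref{small} therefore give $\|\tilde\nabla c\|\les\|c\|_1$.

If instead $c$ is supported in $\{\rho\le\ell^2\ep\}$, then $\|\nabla c\|+\|c/\rho\|\les\|Dc\|$. For the product metric this follows from Lemma~\ref{hardy}, since the Laplacian is the sum of those of the factors and the curvature is $O(\rho^{-2})$. The change to $g'$ is absorbed by the left-hand side.

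Apply these two estimates to $\zeta a$ and $(1-\zeta)a$. By \eqref{scalar}, the commutator term satisfies
\[\big\||d\zeta|\,a\big\|=o(1)\big(\|(1-\zeta)a/\rho\|+\|\tilde\nabla(\zeta a)\|+\|a\|\big),\]
and can be absorbed. Hence
\[\|(1-\zeta)a/\rho\|+\|\tilde\nabla(\zeta a)\|\les\|a\|_1.\]
The first assertion follows from this and the Poincar\'e inequality on circles of length $2\pi\ep$. The second follows from \eqref{small}, because averaging commutes with $D$, and $D-D_0=O(|d\al|)$ on invariant forms.\qed

\nbf{Proposition}\label{L2} For small $\la$:

(i) every exact 2-form $\gamma$ on $M$ has a primitive $\xi$ with $\|\xi\|\les\|\gamma\|$;

(ii) the operator $*_g+\la^{-1}d$ on 3-forms has an inverse $R$ that is uniformly bounded on $L^2$.

\nit{Proof} Normalize the measure of $M$ to have mass 1. Consider a sequence $\la\to0$ and forms with $\|a\|=1$ and $\|Da\|\to0$. By Lemma~\ref{reduce}, $a-\bar a$ and $D_0\bar a$ tend to zero. Lift $\bar a$ to $X$. The curvature is bounded, so $\nabla\bar a$ is bounded in $L^2$, and $\bar a$ is within $O(\la)$ of its $\T$-average.

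That average is a polynomial in $\al_1,\al_2,\al$ whose coefficients are forms on $S$. On such polynomials, $D_0$ is the operator $d+d^*$ of $S$ up to $O(\la)$. A subsequence therefore converges strongly to a non-zero invariant harmonic form $a_\infty$ on $S\times T^3$.

There are no such 1-forms. Hence $\|\xi\|\les\|D\xi\|$ on 1-forms, and the coclosed primitive proves (i).

Next suppose that $*'da=\mu\la a$ for 3-forms $a$, with $\mu\in[-2,-\frac12]$. Then $a$ is coclosed and $\|Da\|=O(\la)$. Passing to a subsequence, we obtain $0\ne a_\infty\in\cH$ and $\mu\to\mu_\infty$. For $u\in\cH$, Stokes' theorem gives
\[\mu\langle a,\tilde u\rangle=\langle a,\la^{-1}*'d\tilde u\rangle.\]
The region $\{\rho\le2\la^2\}$ has measure $o(1)$. By Lemma~\ref{lift} and Proposition~\ref{approx}, the limit of this identity is $\mu_\infty\langle a_\infty,u\rangle=\langle a_\infty,Tu\rangle$. So $\mu_\infty$ is an eigenvalue of $T$, contrary to Lemma~\ref{spec}.

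The operator $*'d$ vanishes on closed forms and has an orthonormal basis of eigenforms on their complement. Thus $*'+\la^{-1}d$ has an inverse of norm at most 2. Since $*_g-*'=o(1)$, a Neumann series gives (ii).\qed

We now return to the metric $g$, which has uniformly bounded geometry at scale $\ep$. Define the H\"older norm
\[\|a\|_*=\sup|a|+\ep\sup|\nabla a|+\ep^{3/2}[\nabla a]_{1/2}.\]
Passing directly from $L^2$ to this norm would lose a large power of $\la$. Instead we descend through the scales by the method of Campanato.

\nbf{Proposition}\label{holder} For each $\eta>0$ and all sufficiently small $\la$, we have $\|R\chi\|_*\le C_\eta\la^{-\eta}\|\chi\|_*$.

\nit{Proof} Extend the projection $Y/\si\to Z/\si$ over the cores to a uniformly Lipschitz map on $M$. Let $B_s$ denote the preimage of a ball of radius $s$, and $\av_s$ the average over $B_s$. For $s\ge\ell^3\ep$, the volume of $B_s$ is comparable to $\ep$ times that of the ball. These volumes are therefore uniformly doubling. Let $s_0$ be small and fixed.

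We claim that, for fixed $\tau\le\frac18$, small $\la$ and $\ell^3\ep/\tau\le s\le s_0$,
\begin{equation}\label{step}
\av_{\tau s}|a|^2\le C\av_s|a|^2+C_\tau s^2\av_s|Da|^2,
\end{equation}
where $C$ is independent of $\tau$, and $D$ is still taken with respect to $g'$.

Multiply $a$ by a cutoff that equals 1 on $B_{s/2}$ and is supported in $B_s$. Let $c$ be the form on $Z$ obtained from the product by Lemma~\ref{reduce}. Then
\[\|a-c\|_{B_{s/2}}+s\|D_0c\|\le Cs\|Da\|_{B_s}+C\|a\|_{B_s}.\]
On $B_{s/2}$ the cutoff is constant, so the proof of that lemma gives the sharper bound
\[\|a-c\|_{B_{s/2}}+s\|D_0c\|_{B_{s/2}}\le Cs\|Da\|_{B_s}+o(1)\|a\|_{B_s}.\]
The manifold $Z$ has bounded curvature and diameter comparable to 1. Its small balls therefore satisfy uniform Dirichlet--Poincar\'e and mean value inequalities \cite{Li}. Solve $D_0^2c_1=D_0^2c$ on the ball of radius $s/2$, with $c_1=0$ on the boundary. Then $\|c_1\|\les s\|D_0c\|_{B_{s/2}}$. The form $c-c_1$ is harmonic, so its squared norm on the ball of radius $s/8$ is at most a constant times its mean square on the ball of radius $s/2$. This proves \eqref{step}.

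Now let $a=R\chi$, so that
\begin{equation}\label{system}
da=\la(\chi-*a),\qquad d*a=d\chi.
\end{equation}
The second equation says that $a-w$ is $g'$-coclosed, where $*'w=\chi+(*'-*)a$. Thus $|w|\les|\chi|+o(1)|a|$. Let $a_1$ be the $g'$-orthogonal projection of $w$ onto the closure of $dC_c^\infty(B_s)$. Then $\|a_1\|\le\|w\|_{B_s}$, and $D(a-a_1)=da$ on $B_s$. Applying \eqref{step} to $a-a_1$, we obtain for small $\la$
\[\av_{\tau s}|a|^2\le C_1\av_s|a|^2+C_\tau\sup|\chi|^2,\]
with $C_1\ge2$ independent of $\tau$.

Choose $\tau$ so that $C_1\le\tau^{-\eta/3}$. Start at $s=s_0$, where Proposition~\ref{L2} bounds the average, and iterate down to a scale comparable to $\ell^3\ep$. As $\ep$ is comparable to $\la^3$, the final average is at most $C_\eta\la^{-\eta}\sup|\chi|^2$. Passing to geodesic balls of radius $\ep$ loses only a power of $\ell$. Schauder estimates at scale $\ep$ for the elliptic system \eqref{system} complete the proof.\qed

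\section{Nearly parallel structures}

The torsion of any $G_2$-structure can be written \cite{Bry} as
\[d\vp=\tau_0\psi+3\tau_1\we\vp+*\tau_3,\qquad d\psi=4\tau_1\we\psi+\tau_2\we\vp,\]
where $\psi=\Theta(\vp)$, $\tau_2\in\Lambda^2_{14}$ and $\tau_3\in\Lambda^3_{27}$. We shall solve only the equation $\tau_3=0$. The next lemma, modelled on an argument of Joyce \cite[\S10.3]{Joy} for the torsion-free case, shows that this suffices.

\nbf{Lemma}\label{gauge} There is a universal $\delta>0$ with the following property. Suppose that a $G_2$-structure on a closed manifold satisfies
\[\tau_3=0,\qquad \tfrac12\la\le\tau_0\le2\la,\qquad |\tau_1|\le\delta\la,\]
and that $\gamma=d\tau_1$ has a primitive $\xi$ with $\la\|\xi\|\le\delta\|\gamma\|$. Then $\vp'=\tau_0^3\vp$ satisfies $d\vp'=\Theta(\vp')$.

\nit{Proof} Put $\nu=d\log\tau_0+\tau_1$. The identity $d^2\vp=0$ reads
\[\tau_0\,\nu\we\psi+\tau_0\,\tau_2\we\vp+3\gamma\we\vp=0.\]
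Its 7-dimensional component is $\tau_0\,\nu\we\psi=-3\gamma_7\we\vp$. In particular $|\nu|\les|\gamma|/\la$. Wedging with $\gamma$ and substituting $\tau_0\psi=d\vp-3\tau_1\we\vp$ gives
\[6\|\gamma_7\|^2\le\Big|\int\nu\we\gamma\we d\vp\Big|+C\delta\|\gamma\|^2.\]
Since $\nu-\xi$ is closed and $\gamma\we d\vp$ is exact,
\[\int\nu\we\gamma\we d\vp=\int\xi\we\gamma\we d\vp=\int\gamma\we\gamma\we\vp=\pm\big(2\|\gamma_7\|^2-\|\gamma_{14}\|^2\big).\]
The second integral is $O(\delta)\|\gamma\|^2$. Hence so are $\|\gamma_7\|^2$ and $\|\gamma_{14}\|^2$, and $\gamma=0$ if $\delta$ is small. Then $\nu=0$, and $d(\tau_0^3\vp)=\tau_0^4\psi$.\qed

\nbf{Theorem}\label{main} For every sufficiently large $N$, the manifold $M_N$ has a smooth $G_2$-structure with $d\vp_N=4*\!\vp_N$. Its Einstein metric $g_N$ has no non-zero Killing fields, and $\pi_1(M_N)$ has order at most 2. There is a constant $c>0$ such that $(M_N,cNg_N)$ converges in the Gromov--Hausdorff sense to $S/\langle\si_1,\si_2\rangle$.

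\nit{Proof} Let $\vp$ be the structure of Proposition~\ref{approx}. The derivative of $\Theta$ at $\vp$ is $*(\frac43\pi_1+\pi_7-\pi_{27})$; see \cite{Joy}. We can therefore write it as
\[a\mapsto-*a+f_a\Theta(\vp)+\xi_a\we\vp,\]
where the function $f_a$ and the 1-form $\xi_a$ depend linearly and algebraically on $a$. Define $Q$ by
\[(1-f_a)\,\Theta(\vp+a)-\xi_a\we(\vp+a)=\Theta(\vp)-*a+Q(a).\]
This is a smooth pointwise function of $a$ that vanishes to second order at 0. Hence
\[\|Q(a)-Q(a')\|_*\les(\|a\|_*+\|a'\|_*)\|a-a'\|_*\]
for small $a,a'$.

We have $\|\chi_0\|_*\les\la$. By Proposition~\ref{holder} with $\eta=\frac14$, the map $a\mapsto R(\chi_0+Q(a))$ is a contraction of the ball $\|a\|_*\le\la^{1/2}$ for small $\la$. Its fixed point solves \eqref{system} with $\chi=\chi_0+Q(a)$. This is a quasilinear system with injective symbol, so $a$ is smooth. By the definitions of $\chi_0$ and $Q$, the form $\tilde\vp=\vp+a$ satisfies
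\[d\tilde\vp=\la(1-f_a)\,\Theta(\tilde\vp)-\la\,\xi_a\we\tilde\vp.\]
Thus $\tau_3=0$, $\tau_0=\la(1+o(1))$ and $\tau_1=o(\la)$. By Proposition~\ref{L2}(i), Lemma~\ref{gauge} applies. So $\vp_N=(\tau_0/4)^3\tilde\vp$ satisfies $d\vp_N=4*\!\vp_N$.

The metric $\hat g=16\la^{-2}g_N$ equals $g'+o(1)$ uniformly. The circles, the torus fibres and the normal slices of the cores all have diameter tending to zero. Hence $(M_N,\hat g)$ converges to $S/\langle\si_1,\si_2\rangle$. By \eqref{scale}, $\la^{-2}$ is a constant multiple of $N$.

A Killing 1-form of $\hat g$ is coexact, and is an eigenform of the Laplacian with eigenvalue $O(\la^2)$. Coexact primitives have least norm, so Proposition~\ref{L2}(i) forces it to vanish.

Finally, removing a submanifold of codimension 3 from $X$ leaves it simply connected. So $\pi_1(Y/\si)$ is generated by the class of the fibre, which generates a normal subgroup, together with lifts of $\tilde\si_1$ and $\tilde\si_2$. Each of these lifts is represented in the end of a copy of $A$. Since the fibre generates $\pi_1(A)=\Z_2$, van Kampen's theorem shows that it generates $\pi_1(M_N)$ and has order at most 2.\qed

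Passing to the universal cover changes the diameter by a bounded factor. Moreover, on a closed manifold with $\mathrm{Ric}\ge0$ the first positive eigenvalue of the Laplacian is at least $\pi^2/\mathrm{diam}^2$ \cite{ZY}. This gives

\nbf{Corollary} There are closed simply connected nearly parallel $G_2$-manifolds, indexed by all large $N$, with $\mathrm{Ric}=6g$, diameter at most $CN^{-1/2}$ and first eigenvalue at least $N/C$, for a constant $C$ independent of $N$.

\nit{Remark} We have not determined the diffeomorphism types of the $M_N$, and do not assert that infinitely many occur. The corollary also leaves open the conjecture of \cite{CJVXY} for Sasaki--Einstein manifolds.

\end{document}
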